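\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bt}{\bar t}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Ground state energy of the low density Hubbard model.\\ The expansion to third order.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
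We compute the ground state energy of the three-dimensional repulsive Hubbard model to third order in $a\rho^{1/3}$, where $a$ is the scattering length and $\rho$ the density. Up to logarithms the remainder is of fourth order, uniformly in the spin polarization and in the repulsion $0\le U\le\infty$. At low density this proves the Huang--Yang formula on the lattice and identifies the term that follows it. As a corollary, the spin per particle of the ground state is at most $a^2\rho^{2/3}$, again up to logarithms.
\end{abstract}

\section{Introduction}

The expansion of the energy of a dilute Fermi gas in powers of the Fermi momentum $k_F$ is one of the classical computations of many body theory. For an unpolarized gas of spin $1/2$ particles in the continuum, in units $\hbar=2m=1$, it reads
\begin{equation}\label{HY}
e=\rho k_F^2\Big[\frac35+\frac2{3\pi}k_Fa+\frac{4(11-2\ln2)}{35\pi^2}(k_Fa)^2+\cdots\Big].
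\end{equation}
The second order term is due to Huang and Yang [HY]. The third order term, proportional to $\rho^{8/3}$, was computed formally in [DM, E]; see [WDS] for its history and [CWB] for unequal spin densities.

The first order term in \eqref{HY} was established by Lieb, Seiringer and Solovej [LSS], and the error was later reduced in [FGHP, Gia, La]. The Huang--Yang term was proved by Giacomelli, Hainzl, Nam and Seiringer for square integrable potentials, with errors $O(\rho^{7/3+1/9})$ from above [GHNS1] and $O(\rho^{7/3+1/120})$ from below [GHNS2]. We know of no proof of the third order term for any model of a dilute spin $1/2$ gas.

On the lattice less is known. For the Hubbard model, Giuliani [G] proved that the interaction raises the energy density by at most $8\pi a\rho_\up\rho_\dn+Ca\rho^2(a\rho^{1/3})^{2/9}$. He deduced that the spin per particle of the ground state is $O((a\rho^{1/3})^{1/2})$, which answered [Li, Problem 3]. Seiringer and Yin [SY] proved the matching lower bound, with exponent $1/15$ in place of $2/9$.

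In this paper we obtain the next two orders, as upper and lower bounds. The simplest case of our result is the following.

\begin{proposition}
Consider the Hubbard model with lattice spacing $r_0$ and repulsion $U\in[0,\infty]$, and let $e_0$ be its energy density at $U=0$. There are explicit numbers $c_1,c_2$ such that, for $\rho_\up=\rho_\dn=\rho/2\to0$,
\[
e=e_0+2\pi a\rho^2+\tfrac4{35}(11-2\ln2)(9\pi)^{2/3}a^2\rho^{7/3}
+(c_1a^3+c_2a^2r_0)\rho^{8/3}+O(\rho^3|\ln\rho|^C).
\]
\end{proposition}

\noindent{\bf Remark.} The lower bound is obtained by completing a square with cubic corrections to the annihilation operators. This idea comes from [CHN, GHNS2], see also [H], and the underlying correlation operator is of the kind used in [FGHP, GHNS1]. For the upper bound we do not construct a trial state. We compute the derivative of the energy with respect to $a$ in the true ground state, which is essentially Tan's contact [Ta, WC], from an equation of Bethe--Goldstone type [BG]. The error in this computation is controlled by the square left over in the lower bound, so that the two estimates close on each other.

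\medskip
The next two subsections define the model and state the results. Section 2 collects preliminary bounds, and Sections 3 and 4 prove the lower and the upper bound. Appendix A contains some a priori estimates on the ground state, and Appendix B studies the coefficients of the expansion.

\subsection{The model}

We use the conventions of [G]. In a cube $\Lambda\subset r_0\mathbb Z^3$ of volume $L^3$, the Hamiltonian of $N$ spin-up and $M$ spin-down fermions is
\begin{equation}\label{ham}
H=-\sum_{i=1}^N\Delta_{x_i}-\sum_{j=1}^M\Delta_{y_j}+U\sum_{i,j}\delta_{x_i,y_j}.
\end{equation}
Here $-\Delta$ is the lattice Laplacian, with symbol $\eps(k)=\sum_{i=1}^3\eps_i(k)$, $\eps_i(k)=2r_0^{-2}(1-\cos k_ir_0)$. The value $U=\infty$ means that double occupancy is forbidden. The scattering length $a$ is given by
\begin{equation}\label{length}
\frac1{8\pi a}=\frac1{Ur_0^3}+\Pi_0,\qquad \Pi_0=\int_k\frac1{2\eps(k)}=\frac\gamma{r_0},
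\end{equation}
where $\int_k$ is the integral over the Brillouin zone with measure $d^3k/(2\pi)^3$, and $\gamma$ is a pure number.

Let $E_0(N,M)$ be the ground state energy. We write $e(\rho_\up,\rho_\dn)$ for the limit of $E_0/L^3$ as $L\to\infty$ with $N/L^3\to\rho_\up$ and $M/L^3\to\rho_\dn$. It is standard that the limit exists and does not depend on the boundary conditions. We put $\rho=\rho_\up+\rho_\dn$ and $e_0=e|_{U=0}$.

\subsection{Main results}

Let $\cF_\sigma=\{\eps\le\mu_\sigma\}$ be the Fermi sea of density $\rho_\sigma$. We label particle excitations by $\alpha=1,2$ and holes by $\alpha=3,4$. Their momentum sets and energies are
\[
\cM_1=\cF_\up^c,\quad\cM_2=\cF_\dn^c,\quad\cM_3=-\cF_\up,\quad\cM_4=-\cF_\dn,\qquad
w_{1}=w_3=|\eps-\mu_\up|,\quad w_2=w_4=|\eps-\mu_\dn|.
\]
For $\{\alpha,\beta,\alpha',\beta'\}=\{1,2,3,4\}$ define a function on $\cM_\alpha\times\cM_\beta$ by
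\[
I_{\alpha\beta}(k_\alpha,k_\beta)=\int_{k_{\alpha'}}\frac{\one(k_{\alpha'}\in\cM_{\alpha'},\,k_{\beta'}\in\cM_{\beta'})}{w_1(k_1)+w_2(k_2)+w_3(k_3)+w_4(k_4)},
\qquad k_1+k_2+k_3+k_4=0.
\]
With norms taken in $L^2(\cM_\alpha\times\cM_\beta)$, set
\begin{equation}\label{coeff}
e_2=\int_{\cM_3\times\cM_4}(\Pi_0-I_{34}),\qquad
e_3=\|\Pi_0-I_{34}\|^2+\|I_{12}\|^2-\|I_{14}\|^2-\|I_{23}\|^2.
\end{equation}
These coefficients do not depend on $U$. They satisfy $|e_2|\le C\rho^{7/3}$ and $|e_3|\le C\rho^{8/3}$ (Appendix B).

\begin{theorem}
There are universal constants $c,C>0$ such that, for all $r_0$, all $U\in(0,\infty]$ and all $\rho_\up,\rho_\dn\in[0,r_0^{-3}]$ with $0<\rho a^3\le c$,
\begin{equation}\label{main}
\big|e-e_0-8\pi a\rho_\up\rho_\dn-(8\pi a)^2e_2-(8\pi a)^3e_3\big|\le Ca^4\rho^3\,|\ln(\rho a^3)|^C .
\end{equation}
\end{theorem}

\noindent{\bf Remarks.}\\
1) The formal continuum expansion contains a term $a^4\rho^3$ whose coefficient is numerically nonzero [WDS]. We therefore expect the remainder in \eqref{main} to be optimal, apart from the logarithm.\\
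2) The theorem also covers small $U$ at any fixed filling. There it justifies perturbation theory for the energy through order $U^3$, although there is no spectral gap. The accuracy of the Hartree--Fock approximation in this regime was studied in [BP].

\medskip
At low density the lattice can be removed from the coefficients. Let $e_2^c,e_3^c$ be defined by \eqref{coeff} with $\eps(k)=k^2$ on $\mathbb R^3$. In this case $\Pi_0-I_{34}$ is read as a single convergent integral over $q=(k_1-k_2)/2$, in which $\Pi_0$ contributes $1/(2q^2)$. Then $(8\pi a)^2e_2^c$ is the Huang--Yang term, which is evaluated in closed form in [GHNS1]. Let $k_\sigma=(6\pi^2\rho_\sigma)^{1/3}$ and
\[
\gamma'=\int_{\mathbb R^3}\frac{d^3k}{(2\pi)^3}\Big(\frac{\one(k\in[-\pi,\pi]^3)}{[2\sum_i(1-\cos k_i)]^2}-\frac1{|k|^4}\Big).
\]

\begin{corollary}
For small $\rho r_0^3$, uniformly in $U\in[0,\infty]$ and in the polarization,
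\begin{align*}
e={}&e_0+8\pi a\rho_\up\rho_\dn+(8\pi a)^2e_2^c+(8\pi a)^3e_3^c\\
&-(8\pi a)^2r_0\,\frac{\gamma+3\gamma'}{40}\,\rho_\up\rho_\dn(k_\up^2+k_\dn^2)
+O\big(a^2r_0^2\rho^3|\ln(\rho r_0^3)|^C\big).
\end{align*}
\end{corollary}

The term linear in $r_0$ comes from the effective range and from the dependence of lattice scattering on the total momentum; compare [WC]. The Proposition is the case $\rho_\up=\rho_\dn$. The proof also gives a bound on the spin, in which the exponent $1/2$ of [G] is replaced by $2$.

\begin{corollary}
Let $S$ be the largest total spin of a ground state of \eqref{ham} at fixed $N+M$, and let $S_{max}=(N+M)/2$. If $(N+M)/L^3\to\rho$ and $0<\rho a^3\le c$, then
\[
\limsup_{L\to\infty}S/S_{max}\le C(a\rho^{1/3})^2|\ln(\rho a^3)|^C.
\]
\end{corollary}

\noindent{\bf Remark.} We do not decide whether this limit is exactly zero at small density [Li, Problem 4].

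\section{Preliminary bounds}

We choose the unit of length so that $\rho=1$, and put $\la=8\pi a$, which is small. Then $\gamma\la\le r_0\le2^{1/3}$ and $\mu_\sigma\le C$. The letters $c,C$ denote universal constants. \emph{In Sections 2--4 and Appendix A, $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le C|\ln\la|^CY$.} For vectors this refers to the norm.

We use periodic boundary conditions, with $L$ large depending on all other parameters. We write $\int_x=r_0^3\sum_x$, $\int_k=L^{-3}\sum_k$ and $\hat f(k)=\int_xf(x)e^{-ikx}$. For momenta we set $|k|=\eps(k)^{1/2}$, which satisfies the triangle inequality. Let $c_\sigma(x)=L^{-3/2}\sum_ke^{ikx}\hat c_{k\sigma}$ be the annihilation operators. An omitted position is always $x=0$. The interaction is
\[
V=u\int_xb^*(x)b(x),\qquad b=c_\dn c_\up,\qquad u=Ur_0^3 .
\]
Keeping $\la$ and $r_0$ fixed, we now let $u$ vary below its physical value, and parametrize it by
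\begin{equation}\label{run}
\frac1g=\frac1u+\Pi_0,\qquad 0<g\le\la-\la^4 .
\end{equation}
In this range $u\le\la^{-2}$.

For each $g$ let $\Psi$ be a normalized ground state which is an eigenvector of the translations, and let $\av\cdot$ be its expectation. We fix the phase of the translations $\tau_y=e^{iPy}$ on Fock space so that $\tau_y\Psi=\Psi$. Thus $\int_yf(-y)\tau_y=\hat f(P)$.

Let $\cE(g)=L^{-3}(E_0-E_0|_{u=0})$. This function is concave in $u$, and the Feynman--Hellmann formula gives, for almost every $g$,
\begin{equation}\label{FH}
\cE'(g)=\|\psi\|^2,\qquad \psi=(u/g)\,b\Psi .
\end{equation}
The following a priori bounds are proved in Appendix A.

\begin{lemma}\label{apriori}
(i) Removing $n$ particles lowers $E_0$ by at most $Cn$.

(ii) $\|\psi\|\le C$ and $\|c_\sigma(x)\psi\|\le C$. This holds for all $0<g<\la$.

(iii) Let $\omega\ge0$ with $\int_y\omega\le C$. Let $\Theta$ and $\Theta_y$ be vectors of the form $X\Psi$, where $X$ is a homogeneous polynomial in the $c_\sigma(x)$ with $\|X\|\le\la^{-C}$. Then
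\begin{align}
\int_y\omega(y)\|c_\sigma(y)\Theta\|^2&\lesssim(1+\|\omega\|_\infty)(\|\Theta\|+\la)^2,\label{loc1}\\
\Big\|\int_y\omega(y)c^*_\sigma(y)\Theta_y\Big\|^2&\lesssim(1+\|\omega\|_\infty)(\max_y\|\Theta_y\|+\la)^2.\label{loc2}
\end{align}
\end{lemma}

\subsection{Particles and holes}

In finite volume $\cF_\up,\cF_\dn$ consist of $N$, respectively $M$, modes of lowest energy, and $\Omega$ is the corresponding Slater determinant. To avoid vanishing denominators we replace $w_\alpha$ by $w_\alpha+\eta$, with $\eta=\la^{12}$. Until the end of Section 4, the symbols $w_\alpha,\rho_\sigma,I_{\alpha\beta},e_2,e_3$ refer to these regularized finite volume quantities.

Write $c_\up=d_1+d_3^*$ and $c_\dn=d_2+d_4^*$, where $d_1,d_2$ contain the modes outside the seas. For a multiplier $m$ with $|m|\le1$ let
\[
d_\alpha[m](x)=L^{-3/2}\sum_{k\in\cM_\alpha}m(k)e^{ikx}\hat d_{\alpha k},\qquad d_\alpha(x,t)=d_\alpha[e^{-tw_\alpha}](x).
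\]
These operators annihilate $\Omega$. We call them and their adjoints \emph{fields}. The norm of a field is $\|m\|_{L^2(\cM_\alpha)}$, and we call the field \emph{bounded} if its norm is at most $C$. All hole fields are bounded.

Let $\cN=\sum\hat d^*_{\alpha k}\hat d_{\alpha k}$ and $H_0=\sum w_\alpha(k)\hat d^*_{\alpha k}\hat d_{\alpha k}$, and put $\fn=\av\cN/L^3$, $h=\av{H_0}/L^3$. Then
\begin{equation}\label{energy}
\cE=h-\eta\fn+u\|b\Psi\|^2 .
\end{equation}
Clearly $\fn\le C$, and $h\le C$ by Lemma \ref{apriori}(i). Conservation of momentum and of the particle numbers gives
\begin{equation}\label{onefield}
d_\alpha[m]\Psi=m(P)d_\alpha\Psi,\qquad\|d_\alpha[m](x)\Psi\|^2\le\fn,\qquad\av{\hat d_{\alpha k}\hat d_{\beta k'}}=0 .
\end{equation}

The density of states of $\eps$ at energy $E$ is at most $C\sqrt E$. Since $w_\alpha\ge\eta$, it follows for large $L$ that $\int_k\one(w_\alpha\le s)\le C(s+s^{3/2})$ for all $s>0$. Put
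\[
\bt=t+r_0^2,\qquad\zeta_t=e^{-\eta t/4}(1+t)^{-1/2},\qquad\xi_t=(1+\bt^{-3/4})\zeta_t,
\]
and note that $\int_0^\infty\xi_t\zeta_t\,dt\lesssim1$. Then $\int_{\cM_\alpha}e^{-tw_\alpha}$ is at most $C\xi_t^2$ for particles and at most $C\zeta_t^2$ for holes. Define
\[
K^t_\alpha(x)=\int_{\cM_\alpha}e^{ikx-tw_\alpha},\qquad\text{so that}\quad\{d_\alpha(x,t),d_\alpha^*(y,s)\}=K_\alpha^{t+s}(x-y).
\]
The same bounds hold for $\|d_\alpha(x,t)\|^2=\|K_\alpha^t\|_2^2$, for $\|K^t_\alpha\|_\infty$ and for $\bt^2\|\partial_tK_\alpha^t\|_2^2$.

For $\alpha=1,2$ and $t\le2$ we also use the splitting
\begin{equation}\label{split}
K_\alpha^t=e^{t(\mu_\sigma-\eta)}p_t-S_\alpha^t
\end{equation}
into a \emph{heat part} and a \emph{sea part}. The functions $\hat S^t_\alpha$ and $\partial_t\hat S_\alpha^t$ are bounded and supported in the sea. The lattice heat kernel $p_t$ is a probability density, and satisfies the standard bounds $p_t\le C\bt^{-3/2}$, $\int_y|y|^2p_t\le Ct$ and $\|\partial_tp_t\|_1\le C/\bt$. In particular $\|\min(1,t+|y|)K_\alpha^t\|_2\le C\bt^{-1/4}$. For $G_t=K_1^tK_2^t$, Schwarz's inequality therefore gives
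\begin{equation}\label{G1}
\|G_t\|_1+\bt\,\|\partial_tG_t\|_1\le C\xi_t^2,\qquad
\int_y\min(1,t+|y|)\big(|G_t|+\bt\,|\partial_tG_t|\big)\le\frac C{\bt}\quad(t\le1).
\end{equation}
For $t\le1$ we also have $|\hat G_t(0)-\int_ke^{-2t\eps}|\le Ct^{-1/2}$, and hence
\begin{equation}\label{G2}
\int_0^1\hat G_t(0)\,dt=\Pi_0+O(1).
\end{equation}

The kernels $K_\alpha^t$ have no useful $L^1$ bound, because of the sharp Fermi surface. The next lemma takes the place of such a bound.

\begin{lemma}\label{car}
(a) Let $X,Y$ be products of at most two fields each, and let $\kappa$ be the product of the norms of all these fields. Then, for any kernel $J$ and vectors $\Theta,\Theta'$,
\[
\Big|\int_yJ(y)\av{\tau_y\Theta,XY(y)\Theta'}\Big|\le C\kappa\|\hat J\|_\infty\|\Theta\|\|\Theta'\|.
\]
(b) If $X$ is a product of three bounded fields, then $\|\int_yf(y)X(y)\|\le C\|f\|_2$.

\noindent(c) Let $\phi_1,\phi_2,\phi_3$ be annihilation fields with distinct labels, and $F=\int_yf(y)(\phi_1\phi_2\phi_3)(y)$. Then
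\[
\|F\Theta\|^2+\|F^*\Theta\|^2\le\|f\|_2^2\min_{i<j}\|\phi_i\|^2\|\phi_j\|^2\,\|\Theta\|^2+\sum_{i<j}\int_y|f(y)|^2\|(\phi_i\phi_j)(y)\Theta\|^2 .
\]
\end{lemma}

\begin{proof}
For (a), move the fields at $y$ to the left of those at $0$. Each anticommutator multiplies the kernel by a function whose Fourier transform has $L^1$ norm at most the product of the norms of the two fields. Every resulting term has the form $\int_yJ'(y)\av{\tau_yY'^*\Theta,X'\Theta'}$, which is at most $\|\hat J'\|_\infty\|Y'^*\Theta\|\|X'\Theta'\|$.

For (b), reorder $\{X^*(x),X(y)\}$ in the same way. The uncontracted terms cancel. The others have the form $J(x-y)Y(y)Y'(x)$ with $\|\hat J\|_\infty,\|Y\|,\|Y'\|\le C$. By Plancherel's theorem, the anticommutator of $\int fX$ with its adjoint is at most $C\|f\|_2^2$.

For (c), let $J_i=\{\phi_i(x),\phi_i^*(y)\}$ and $n_i=\phi_i^*(y)\phi_i(x)$. Then
\[
\{F,F^*\}=\int_{x,y}f(x)\overline{f(y)}\Big[\prod_i(J_i-n_i)+\prod_in_i\Big].
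\]
The terms cubic in $n$ cancel. The linear terms are nonpositive, because a product of positive definite kernels is positive definite. The constant and the quadratic terms give the stated bound, since $0\le\hat J_i\le1$ and $\|\hat J_i\|_1=\|\phi_i\|^2$.
\end{proof}

\subsection{The correlations}

Decompose $b=b_0+b_1+b_2$, where
\[
b_0=d_4^*d_3^*,\qquad b_1=d_4^*d_1-d_3^*d_2,\qquad b_2=d_2d_1,
\]
and put $B=b_0+b_1$. The operators $b_0(x,t)$ and $b_2(x,t)$ are built in the same way from the $d_\alpha(x,t)$. In first order perturbation theory the ground state would be $\Omega-gA\Omega$, with
\[
A=\int_0^\infty dt\int_xb_2^*(x,t)b_0(x,t).
\]
We set $T_\alpha[m]=[d_\alpha[m],A]$ and $T_\alpha=T_\alpha[1]$. If $X=d_\alpha[m]d_\beta[m']$, we set $\widetilde X=\{d_\alpha[m],T_\beta[m']\}$. This is the quadratic creation operator with $\widetilde X\Omega=XA\Omega$. For $X=b_2(0,t)$ it equals
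\[
\Sigma_t=\int_0^\infty ds\int_yG_{t+s}(-y)\,b_0(y,s).
\]
Finally let $D=\Pi_0b_0-\Sigma_0$. Performing the time integrals in momentum space gives
\begin{equation}\label{ident}
\av{b_0\Omega,D\Omega}=e_2,\qquad\|D\Omega\|=\|\Pi_0-I_{34}\|,\qquad\|d_\alpha d_\beta A\Omega\|=\|I_{\alpha'\beta'}\|.
\end{equation}

A \emph{hole pair of weight $s$} is a superposition of operators $d_4[m]^*d_3[m']^*$ whose coefficients have total variation at most $s$. For example, $b_0(y,t)-b_0$ is a hole pair of weight $C\min(1,t+|y|)$. By \eqref{G1} and \eqref{G2}, $\Sigma_t$ is a hole pair of weight $O(\bt^{-1/2})$ for $t\le1$, and $D$ is a hole pair of weight $O(1)$.

The integrand of $T_\alpha[m]^*$ at time $t$ has the form considered in Lemma \ref{car}(c), with $\|f\|_2\le\|K^t_\alpha\|_2$. Writing $T^\#$ for $T$ or $T^*$, we get
\begin{equation}\label{Tbound}
\|T_\alpha[m]^\#\Theta\|\le C\|\Theta\|+C\sum_{\beta=1,2}\int_0^\infty\xi_t\zeta_t\Big(\int_y\omega_t(y)\|d_\beta(y,t)\Theta\|^2\Big)^{1/2}dt .
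\end{equation}
Here $\omega_t=|f|^2/\xi_t^2$ if $\alpha$ is a particle and $\omega_t=|f|^2/\zeta_t^2$ if $\alpha$ is a hole. In both cases $\int\omega_t\le C$, and in the second case also $\omega_t\le C$. In particular $\|T_\alpha\Psi\|\lesssim1$.

We shall show that $\psi$ is close to $Z\Psi$, where $Z=B+gD$. Put $Z_t=b_0(0,t)+\one(t\le1)(b_1+gD)$, so that $Z_0=Z$, and define
\begin{gather*}
\theta_1=\int_0^\infty\hat K_1^t(P)\,d_2^*(0,t)Z_t\Psi\,dt,\qquad
\theta_2=-\int_0^\infty\hat K_2^t(P)\,d_1^*(0,t)Z_t\Psi\,dt,\\
\theta_3=T_3\Psi,\qquad\theta_4=T_4\Psi .
\end{gather*}
If $Z_t$ is replaced by $b_0(0,t)$, then $\theta_1,\theta_2$ become $T_1\Psi,T_2\Psi$. All errors will be measured by the number $\nu\ge\la$ defined by
\begin{equation}\label{nu}
\tilde h=\sum_\alpha\|w_\alpha(P)^{1/2}(d_\alpha\Psi+g\theta_\alpha)\|^2,\qquad\nu=(\tilde h+\la^4)^{1/4}.
\end{equation}
At the end we shall find that $\nu\lesssim\la$.

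For $q=1,2,4,\dots$ let $d_{\alpha,q}=d_\alpha[\one(q\le1+|k|<2q)]$. Only the values $q\le C/r_0\le C/\la$ occur, so a sum over $q$ costs a logarithm.

\begin{lemma}\label{basic}
(i) We have $\nu\lesssim1$, $\fn\lesssim\nu^2$ and $\|\theta_\alpha-T_\alpha\Psi\|\lesssim\nu$. For $\alpha,\beta\in\{1,2\}$ and $t\le1$,
\begin{equation}\label{dyad}
\|\one(1+|P|\ge q)T_\alpha\Psi\|\lesssim q^{-1/2},\qquad\|d_{\alpha,q}\Psi\|\lesssim q^{-1/2}\nu,\qquad\|d_\alpha(y,t)d_\beta\Psi\|\lesssim\bt^{-1/2}\nu .
\end{equation}
(ii) We have $\|T_1\|,\|T_2\|\le C$. For every $\alpha$, the following vectors are $O(\nu)$:
\begin{itemize}
\item $T_\alpha[m]\phi\Psi$, where $\phi$ is a bounded annihilation field;
\item $T_\alpha^\#d_\beta\Psi$ and $T_\alpha d_{\beta'}d_\beta\Psi$, where $\beta$ is arbitrary and $\beta'$ is a hole;
\item $T_\alpha^*X\Psi$, where $X$ is one of $1,d_3^*,d_4^*,b_0$.
\end{itemize}
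\end{lemma}

\begin{proof}
(i) We have $\|Z_t\Psi\|\lesssim\zeta_t^2$, and $w_\alpha\ge cq^2$ on $1+|k|\ge q$ when $q\ge C$. Since $\int e^{-ctq^2}\xi_t\zeta_t^2dt\le Cq^{-1/2}$, the first bound in \eqref{dyad} follows, and so does the same bound for $\theta_1,\theta_2$. Summing over $q$ gives $\|w_\alpha^{1/2}\theta_\alpha\|^2\lesssim1/\la$. Hence $\tilde h\lesssim h+\la\lesssim1$.

The modes with $w_\alpha\le\nu^2$ contribute $O(\nu^2)$ to $\fn$, by the Pauli principle. The other modes contribute at most $2\tilde h/\nu^2+2\la^2\sum\|\theta_\alpha\|^2\lesssim\nu^2$. It follows that $\|(b_1+gD)\Psi\|\lesssim\nu$, which gives the bound on $\theta_\alpha-T_\alpha\Psi$.

For $q\ge C$, \eqref{nu} gives $\|d_{\alpha,q}\Psi\|\lesssim q^{-1}\nu^2+\la q^{-1/2}$. For smaller $q$ we use $\fn\lesssim\nu^2$. To prove the last bound, decompose the two fields into shells $q$ and $q'$, and estimate the field in the lower shell by its norm. Each term is $O(e^{-ctq^2}\min(q,q')^{3/2}\max(q,q')^{-1/2}\nu)$, and $qe^{-ctq^2}\le C\bt^{-1/2}$.

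(ii) In $T_1$ and $T_2$ use \eqref{split} for $t\le1$. The heat part has norm at most $C\xi_t$ because $\|p_t\|_1=1$, and the sea part obeys the same bound by Lemma \ref{car}(c). For $t\ge1$ that lemma gives $C\zeta_t^3$. Thus $\|T_1\|,\|T_2\|\le C$.

The first item follows from \eqref{Tbound} and $\|d_\beta(y,t)\phi\Psi\|\le\|\phi\|\sqrt{\fn}$. In the second item the only remaining case is that of a hole $\alpha$ and a particle $\beta$. We use \eqref{Tbound} again, and remove the bounded factor $d_{\beta'}$ if it is present. For $t\ge1$ the particle field at $(y,t)$ is bounded. For $t\le1$ it is, by \eqref{split}, a bounded multiple of $(p_t*c_\sigma)(y)$ plus a bounded operator. So \eqref{loc1} applies, with $\Theta=d_\beta\Psi$ and the bounded weight $\omega_t*p_t$.

The integrand of $T_\alpha^*\Psi$ is a function of $P$, bounded by one, applied to three annihilation fields acting on $\Psi$. Letting a particle field act first, we bound it by $O(\xi_t\zeta_t\nu)$. Commuting $T_\alpha^*$ through hole creators produces terms whose kernel is a product of at least two $K$'s. We bound its $L^1$ norm by Schwarz's inequality. A particle field still remains to act on $\Psi$, so these terms are $O(\xi_t\zeta_t\nu)$ as well.
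\end{proof}

For a quadratic polynomial $F$ in the creation operators $\hat d^*_{\alpha k}$, define a seminorm by
\[
\|F\|_\Psi^2=\|F^*\Psi\|^2+\sum_{\alpha,k}\|[\hat d_{\alpha k},F]^*\Psi\|^2 .
\]
We call $F$ \emph{regular} if it is homogeneous, $\|F\Omega\|\lesssim1$ and $\|F\|_\Psi\lesssim\nu$. By \eqref{onefield}, hole pairs of weight $O(1)$ are regular.

\begin{lemma}\label{reg}
If $F,F'$ are regular, $\phi\in\{d_3,d_4\}$ and $\alpha$ is arbitrary, then
\begin{equation}\label{R}
\av{F\Psi,F'\Psi}=\av{F\Omega,F'\Omega}+O(\nu^2),\quad
\av{\phi^*d_\alpha\Psi,F\Psi}=O(\nu^2),\quad
\av{\phi^*T_\alpha\Psi,F\Psi}=O(\nu).
\end{equation}
\end{lemma}

\begin{proof}
Normal ordering gives
\[
F^*F'=\av{F\Omega,F'\Omega}+F'F^*-\sum_{\alpha,k}[\hat d_{\alpha k},F'][\hat d_{\alpha k},F]^* .
\]
This proves the first claim. It also shows that $\|F\phi\Psi\|^2\le\|F\Omega\|^2\|\phi\Psi\|^2+\|\phi F^*\Psi\|^2\lesssim\nu^2$. Hence $\phi F\Psi=\ell^*\Psi+O(\nu)$, where $\ell^*=[\phi,F]$ is a linear creation operator of norm $\|\phi F\Omega\|\lesssim1$. By the last identity in \eqref{onefield}, $\av{d_\alpha\Psi,\ell^*\Psi}=0$ and $\av{\{T_\alpha^*,\ell^*\}}=0$. The latter gives $\av{T_\alpha\Psi,\ell^*\Psi}=-\av{\ell\Psi,T_\alpha^*\Psi}=O(\nu)$.
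\end{proof}

The next lemma says that two annihilation fields act on $\Psi$ as first order perturbation theory predicts.

\begin{lemma}\label{pair}
Let $X=b_2(0,1)$, or let $X=d_\alpha d_\beta$ with $\alpha\ne\beta$ and at least one hole. Then $\widetilde X$ is regular and
\begin{equation}\label{P}
X\Psi=-g\widetilde X\Psi+O(\nu^2).
\end{equation}
In the second case we also have $[X,A]\Psi=\widetilde X\Psi+O(\nu)$.
\end{lemma}

\begin{proof}
In the first case $\widetilde X=\Sigma_1$ is a hole pair of weight $O(1)$. In the second,
\[
\widetilde X=\pm\int_0^\infty dt\int_yJ_t(-y)\,d_{\alpha'}^*(y,t)d_{\beta'}^*(y,t),\qquad J_t=K_\alpha^tK_\beta^t .
\]
The adjoint of the integrand, applied to $\Psi$, has norm at most $\|J_t\|_1\|d_{\alpha'}(0,t)d_{\beta'}(0,t)\Psi\|\lesssim\xi_t\zeta_t^2\nu$. By Plancherel's theorem, the sum in the squared seminorm of the integrand is at most $2\|J_t\|_2^2\fn$, and $\|J_t\|_2\le C\xi_t\zeta_t^2$. Together with \eqref{ident} and Appendix B, this proves regularity. The last claim of the lemma follows from $[X,A]=\widetilde X-T_\beta d_\alpha+T_\alpha d_\beta$ and Lemma \ref{basic}(ii).

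To prove \eqref{P}, decompose both fields into energy shells $2^j\le w<2^{j+1}$. There are at most $C|\ln\la|$ shells. Since $\widetilde X$ is bilinear and antisymmetric in the two fields, it suffices to treat $\phi\,d_\beta[m]$, with $\phi$ in shell $i$ and $m$ in shell $j\ge i$. In both cases of the lemma $\|\phi\|\le C\min(1,2^{i/2})$. We have
\[
\big(\phi\,d_\beta[m]+g\{\phi,T_\beta[m]\}\big)\Psi
=\phi\,m(P)(d_\beta\Psi+g\theta_\beta)-g\phi\,m(P)(\theta_\beta-T_\beta\Psi)+gT_\beta[m]\phi\Psi .
\]
The first term is at most $C2^{(i-j)/2}\tilde h^{1/2}\le C\nu^2$. The other two are $O(\la\nu)$ by Lemma \ref{basic}.
\end{proof}

We apply this to the low energy part of the interaction.

\begin{lemma}\label{BB}
Let $e_3'=e_3-\|D\Omega\|^2$. Then
\[
\|B\Psi\|^2=\rho_\up\rho_\dn+g^2e_3'+O(\nu^3),\qquad\av{[A^*,B^*B]}=-ge_3'+O(\nu^2).
\]
\end{lemma}

\begin{proof}
With $n_\alpha=d_\alpha^*d_\alpha$, normal ordering gives
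\begin{align}
B^*B={}&\rho_\up\rho_\dn+\rho_\dn(c_\up^*c_\up-\rho_\up)+\rho_\up(c_\dn^*c_\dn-\rho_\dn)\notag\\
&+n_3n_4-n_2n_3-n_1n_4+\big[(d_4d_2)^*d_3d_1+{\rm h.c.}\big]\label{wick}\\
&-\big[n_3d_4d_2+n_4d_3d_1+{\rm h.c.}\big].\notag
\end{align}
The first line has expectation $\rho_\up\rho_\dn$. It does not contribute to the commutator, because $A$ commutes with the translations and with the particle numbers.

The terms in the second line have the form $\pm X^*Y$, with $X,Y$ as in Lemma \ref{pair}. By Lemmas \ref{reg} and \ref{pair},
\begin{gather*}
\av{X^*Y}=g^2\av{\widetilde X\Omega,\widetilde Y\Omega}+O(\nu^3),\\
\av{[A^*,X^*Y]}=\av{[X,A]\Psi,Y\Psi}=-g\av{\widetilde X\Omega,\widetilde Y\Omega}+O(\nu^2).
\end{gather*}
The vectors $d_4d_2A\Omega$ and $d_3d_1A\Omega$ are orthogonal. By \eqref{ident}, the scalar products therefore add up to $e_3'$.

For the third line consider $n_3X$ with $X=d_4d_2$; the other term is symmetric. Lemmas \ref{basic}--\ref{pair} give
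\begin{gather*}
\av{n_3X}=-g\av{n_3\Psi,\widetilde X\Psi}+O(\nu^3)=O(\nu^3),\qquad
\av{[A^*,n_3X]}=\av{d_3^*T_3\Psi,X\Psi}=O(\nu^2),\\
\av{[A^*,X^*n_3]}=\av{T_3X\Psi,d_3\Psi}+\av{[X,A]\Psi,n_3\Psi}=O(\nu^2).\qedhere
\end{gather*}
\end{proof}

\section{The lower bound}

Let $E_3(g)=g\rho_\up\rho_\dn+g^2e_2+g^3e_3$. In this section we prove
\begin{equation}\label{lower}
\cE(g)\ge E_3(g)+\tilde h-O(\la\nu^3).
\end{equation}
Expanding the square in \eqref{nu}, we write $\tilde h=h+2g\re Q_1+g^2Q_2$, with
\[
Q_1=\sum_\alpha\av{\theta_\alpha,w_\alpha(P)d_\alpha\Psi},\qquad Q_2=\sum_\alpha\av{\theta_\alpha,w_\alpha(P)\theta_\alpha}.
\]

In $Q_1$ the factor $w_\alpha$ acts as $-\partial_t$ on $d_\alpha(0,t)$, so the sum over $\alpha$ produces total derivatives:
\begin{align}
Q_1&=-\int_0^\infty\partial_t\av{b_0(0,t)\Psi,b_2(0,t)\Psi}dt-\int_0^1\partial_t\av{(b_1+gD)\Psi,b_2(0,t)\Psi}dt\notag\\
&=\av{Z\Psi,b_2\Psi}+g^2\av{D\Omega,\Sigma_1\Omega}+O(\nu^3).\label{Q1}
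\end{align}
For the boundary term at $t=1$ we used \eqref{P} and \eqref{R}.

We compute $Q_2$ by comparing it with the number $Q_2^0$ obtained on replacing $\Psi$ by $\Omega$.

\medskip\noindent\emph{The holes.} The term $\alpha=3$ equals
\[
\iint dt\,ds\int_yJ(-y)\Big\langle\prod_{\beta=1,2,4}d_\beta(0,t)d_\beta^*(y,s)\Big\rangle,\qquad J=-\partial_tK_3^{t+s},
\]
where $\|\hat J\|_\infty\le C$ and $\|\hat J\|_1\le C\zeta_t\zeta_s$. Substitute
\begin{equation}\label{contr}
d_\beta(0,t)d_\beta^*(y,s)=K_\beta^{t+s}(-y)-d_\beta^*(y,s)d_\beta(0,t)
\end{equation}
for $\beta=1$, then in the contracted term for $\beta=2$, and then for $\beta=4$. This gives the value in $\Omega$ and three errors. We bound each error by Lemma \ref{car}(a), with $\Theta=d_\beta(0,s)\Psi$ and $\Theta'=d_\beta(0,t)\Psi$. The Fourier transforms of the three kernels are bounded by $C$, $C\xi_t\xi_s$ and $C\xi_t\xi_s\zeta_t\zeta_s$, respectively. So every error is $O(\xi_t\zeta_t\xi_s\zeta_s\nu^2)$, which integrates to $O(\nu^2)$. The same holds for $\alpha=4$.

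\medskip\noindent\emph{The particles: exchange terms.} The term $\alpha=1$ equals
\[
\iint dt\,ds\int_yJ(-y)\av{Z_t^*d_2(0,t)d_2^*(y,s)Z_s(y)},\qquad J=-\partial_tK_1^{t+s}.
\]
By \eqref{contr} it is a direct term minus the exchange term
\begin{equation}\label{exch}
\iint dt\,ds\int_yJ(-y)\av{d_2(y,s)Z_t\Psi,\,d_2(0,t)Z_s(y)\Psi}.
\end{equation}
The exchange term vanishes in $\Omega$. We claim that it is $O(\nu^2)$ in $\Psi$. Note that $d_2$ commutes with $Z_t$.

For $t,s\le1$ split $J$ according to \eqref{split}. By \eqref{dyad}, $\|d_2(y,s)Z_t\Psi\|\lesssim\bar s^{-1/2}\nu$. The heat part thus contributes
\[
O(\nu^2)\int_0^1\!\!\int_0^1\frac{dt\,ds}{(\bt+\bar s)(\bt\bar s)^{1/2}}=O(\nu^2).
\]
Let $J'$ be the remaining kernel: the sea part if $t,s\le1$, and $J$ otherwise. Then $\|\hat J'\|_\infty+\|J'\|_2\le C$. Write $Z_t=Y_t+\one(t\le1)b_1$, where $Y_t$ is a hole pair. There are three kinds of terms.
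\begin{itemize}
\item With two factors $Y$, Lemma \ref{car}(a) applied to $d_2(0,s)\Psi$ and $d_2(0,t)\Psi$ gives $O(\zeta_t^2\zeta_s^2\nu^2)$.
\item With two factors $b_1$ we have $t,s\le1$. Lemma \ref{car}(a), applied to the complex conjugate with $\Theta=\Theta'=b_1\Psi$, gives $O(\xi_t\xi_s\nu^2)$.
\item The term with $Y_t$ and $b_1(y)$ has $s\le1$. After a translation it equals $\av{d_2(0,s)\Psi,Fb_1\Psi}$, where $F=\int_xJ'(x)Y_t^*(x)d_2(x,t)$. By Lemma \ref{car}(c), $\|F\|\lesssim\xi_t\zeta_t$. The other mixed term is symmetric.
\end{itemize}
All these bounds integrate to $O(\nu^2)$, which proves the claim. The case $\alpha=2$ is the same.

\medskip\noindent\emph{The particles: direct terms.} The two direct terms add up to $\mathcal D[\av{Z_t^*Z_s(y)}]$, where
\[
\mathcal D[f]=-\iint dt\,ds\int_y\partial_tG_{t+s}(-y)\,f(t,s,y).
\]
Suppose that $|f|\le1$, and that $|f(t,s,y)-f(0,0,0)|\le t+s+|y|$ when $t+s\le1$. Then
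\begin{equation}\label{direct}
\mathcal D[f]=\Pi_0f(0,0,0)+O(1).
\end{equation}
Indeed, by \eqref{G1} the region $t+s>1$ contributes at most $C\int_1^\infty\xi_t^2dt\lesssim1$. In the other region, replacing $f$ by $f(0,0,0)$ costs at most $C\int_0^1dt/\bt\lesssim1$. Finally $-\int_0^1t\,\partial_t\hat G_t(0)dt=\Pi_0+O(1)$ by \eqref{G2}.

The difference of the expectations of $Z_t^*Z_s(y)$ in $\Psi$ and in $\Omega$ satisfies these hypotheses up to a factor $O(\nu^2)$. For the terms containing a hole pair $Y$ this follows from \eqref{R}, because $Y_t(y)-Y_0$ has weight $O(t+|y|)$ for $t\le1$. For the term $\av{b_1\Psi,e^{iPy}b_1\Psi}$ it follows from $\av{b_1\Psi,(1+|P|)b_1\Psi}\lesssim\nu^2$, which is a consequence of \eqref{dyad}. We have proved that
\[
Q_2-Q_2^0=\Pi_0\big(\|Z\Psi\|^2-\|Z\Omega\|^2\big)+O(\nu^2).
\]

\noindent\emph{The value in $\Omega$.} We have $b_1\Omega=0$ and $T_\alpha\Omega=d_\alpha A\Omega$. The terms of $Q_2^0$ of order $0$ and $1$ in $g$ are therefore integrals of total derivatives, as in \eqref{Q1}. The term of order $2$ is given by \eqref{direct}. Hence
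\[
Q_2^0=\av{b_0\Omega,\Sigma_0\Omega}+2g\re\av{D\Omega,(\Sigma_0-\Sigma_1)\Omega}+g^2\Pi_0\|D\Omega\|^2+O(\la^2).
\]

We now insert $\Sigma_0=\Pi_0b_0-D$ and collect the results. The terms containing $\Sigma_1$ cancel, and we find
\[
h=\tilde h-2g\re\av{Z\Psi,b_2\Psi}-g^2\Pi_0\|Z\Psi\|^2+g^2e_2+2g^3\|D\Omega\|^2+O(\la\nu^3).
\]
For the interaction we use $u\|b\Psi\|^2\ge2g\re\av{Z\Psi,b\Psi}-(g^2/u)\|Z\Psi\|^2$. By \eqref{energy} and \eqref{run},
\[
\cE\ge\tilde h+g\big(2\re\av{Z\Psi,B\Psi}-\|Z\Psi\|^2\big)+g^2e_2+2g^3\|D\Omega\|^2-O(\la\nu^3).
\]
The bracket equals $\|B\Psi\|^2-g^2\|D\Psi\|^2$. So \eqref{lower} follows from Lemmas \ref{reg} and \ref{BB}.

\section{The upper bound}

In this section we prove that
\begin{equation}\label{upper}
\|\psi\|^2=E_3'(g)+O(\nu^3),
\end{equation}
and then integrate \eqref{FH}. The main step is to justify the approximation $\psi\approx Z\Psi$, uniformly in the strength of the repulsion.

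\begin{lemma}\label{contact}
The vector $\chi=\psi-Z\Psi$ satisfies $\|\chi\|\lesssim\nu^{3/2}$, and $\|\one(|P|\le q)\chi\|\lesssim q^{1/2}\nu^2$ for $q\ge1$.
\end{lemma}

\begin{proof}
We may assume $q\le C/r_0$. Let $\cH=H-\mu_\up N_\up-\mu_\dn N_\dn-{\rm const}$, where $N_\sigma$ are the number operators and the constant is chosen so that $\cH\Psi=0$. Up to a constant, $\cH=H_0-\eta\cN+V$. We apply functions of $\cH$ only in the sector $(N-1,M-1)$, where $\cH\ge-C$ by Lemma \ref{apriori}(i). Put $\delta=\|\chi\|$ and $\psi'=\psi-b_0\Psi$, so that $\|\psi'\|\lesssim\nu+\delta$.

\medskip\noindent\emph{Step 1: an equation for $\chi$.} We shall use
\begin{equation}\label{smooth}
\one(|P|\le q)\le Ce^{-|P|^2/q^2}=C\int_xp_{q^{-2}}(x)\tau_x .
\end{equation}
Together with \eqref{loc2}, this gives $\|\one(|P|\le q)c_\sigma^*\psi\|\lesssim q^{3/2}$. For $X=c_\dn[m']c_\up[m]$, with multipliers inserted as for the fields, the anticommutation relations give
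\[
[X,V]\Psi=g\big(c_\dn[m']\,m(P)c_\dn^*\psi+c_\up[m]\,m'(P)c_\up^*\psi-(m*m')(P)\psi\big).
\]
If one multiplier is supported in $|k|\le C$ and the other in $|k|\le Cq$, it follows that
\begin{equation}\label{XV}
\|[X,V]\Psi\|\lesssim\la q^{3/2}.
\end{equation}
For $X=b_2(0,t)$ we write the same commutator as $g\hat G_t(P)\psi-gR_t$, where
\[
R_t=\int_y\big[K_1^t(-y)c_\dn^*(y)d_2(0,t)+K_2^t(-y)c_\up^*(y)d_1(0,t)\big]\tau_y\psi .
\]

Let $f_t=(b_2(0,t)+g\Sigma_t)\Psi$. We have
\[
[b_2(0,t),H_0]=-\partial_tb_2(0,t),\qquad[\Sigma_t,H_0]=-\partial_t\Sigma_t-\int_yG_t(-y)b_0(y).
\]
Since $\cH X\Psi=-[X,\cH]\Psi$ for any $X$, we obtain
\begin{equation}\label{heat}
(\partial_t-\cH)f_t=g\hat G_t(P)\psi'-gR_t+R_t' .
\end{equation}
Here $R_t'$ consists of $g[\Sigma_t,V]\Psi$ and of the terms proportional to $\eta$. By \eqref{XV}, $\|R_t'\|\lesssim\la^2\bt^{-1/2}$.

By \eqref{run}, $f_0=(g/u)\psi'-(b_1+gD)\Psi$, and by Lemma \ref{pair}, $\|f_1\|\lesssim\nu^2$. Define
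\[
\Pi(E,k)=\int_0^1e^{-tE}\hat G_t(k)\,dt\ge0,\qquad\cT(E,k)=\frac1{g/u+g\Pi(E,k)},
\]
and write $\cT$ also for $\cT(\cH,P)$. Multiplying \eqref{heat} by $e^{-t\cH}$ and integrating over $[0,1]$, we find
\begin{equation}\label{chi}
\chi=(\cT-1)(b_1+gD)\Psi+\cT e^{-\cH}f_1+\int_0^1\cT e^{-t\cH}(gR_t-R_t')\,dt .
\end{equation}

\noindent\emph{Step 2: the operator $\cT$.} For $E\ge-C$ we have
\begin{equation}\label{Tm}
\cT\le C\min(\la^{-3},\,1+\la^2|E|).
\end{equation}
Indeed, $\cT\le u/g=1+u\Pi_0$. This gives the first bound, and also the second if $u\Pi_0\le1$. If $u\Pi_0>1$, then $r_0\le2\gamma g$ is small, and $\hat G_t\ge cr_0^{-3}$ for $t\le r_0^2$. Hence $g\Pi\ge c(1+r_0^2|E|)^{-1}$, and \eqref{Tm} follows.

Consequently $\|\cT e^{-t\cH}\|\le C\min(\la^{-3},1+\la^2/t)$. This is bounded for $t\ge\la^2$, and its integral over $[0,\la^2]$ is $O(\la^2)$. On that interval $\bt$ is comparable to $r_0^2$. So in integrals of the powers of $\bt$ below, the factor $\cT e^{-t\cH}$ costs only a logarithm. In particular $f_1$ and $R_t'$ contribute $O(\nu^2)$ to \eqref{chi}.

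By \eqref{G1} and \eqref{G2}, $|\Pi-\Pi_0|\lesssim\min(1+|k|+|E|^{1/2},\,r_0^{-1})$. Since $\cT-1=g\cT(\Pi_0-\Pi)$, we get
\[
|\cT-1|\lesssim\la(1+|k|+|E|^{1/2})+\la^2|E|\lesssim\la(q+|E|/q)\qquad\text{for }|k|\le Cq .
\]
Let $b_{1,q}$ be the part of $b_1$ containing $d_{1,q}$ and $d_{2,q}$. On the vector $b_{1,q}\Psi$, the operator $1+|P|$ is comparable to $q$. By \eqref{dyad} and \eqref{XV}, $\|b_{1,q}\Psi\|\lesssim q^{-1/2}\nu$ and $\|\cH b_{1,q}\Psi\|\lesssim q^{3/2}\nu$. Similarly $D\Psi$ has bounded momentum, and $\|D\Psi\|+\|\cH D\Psi\|\lesssim1$. Therefore
\begin{equation}\label{T1}
\|\one(|P|\le q)(\cT-1)(b_1+gD)\Psi\|\lesssim\la\nu q^{1/2}.
\end{equation}

\noindent\emph{Step 3: the three body term.} Let $\sigma_t=\la+\max\|d_\alpha(x,t)\psi\|$, with the maximum taken over $x$ and $\alpha=1,2$. By Lemma \ref{apriori}(ii) and \eqref{split}, $\sigma_t\le C$. Using also $\psi=Z\Psi+\chi$ and \eqref{dyad}, we get
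\begin{equation}\label{sigma}
\sigma_t\lesssim\nu\bt^{-1/2}+\min(1,\delta\bt^{-3/4}).
\end{equation}
We claim that
\begin{equation}\label{Rt}
\|\one(|P|\le q)R_t\|\lesssim(\bt+q^{-2})^{-3/4}\sigma_t+\bt^{-3/4}(\nu+\delta).
\end{equation}
It suffices to consider the first term of $R_t$, in which we split $K_1^t$ by \eqref{split}.

After applying \eqref{smooth}, the heat part takes the form $\int_y\omega(y)c_\dn^*(y)\Theta_y$, up to a bounded factor. Here $\omega=p_{t+q^{-2}}$, and $\Theta_y$ is a convex combination of the vectors $d_2(x,t)\tau_y\psi$. So \eqref{loc2} gives the first term of \eqref{Rt}.

In the sea part write $\psi=b_0\Psi+\psi'$. The contribution of $b_0\Psi$ is $Fd_2(0,t)\Psi$, with $F=\int_yS_1^t(-y)c_\dn^*(y)b_0(y)$. Only bounded momenta of $c_\dn^*$ enter $F$. Hence $\|F\|\le C$ by Lemma \ref{car}(b), and this contribution is $O(\nu)$. The contribution of $\psi'$ is
\[
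\widehat{S_1^tK_2^t}(P)\psi'-d_2(0,t)\hat S_1^t(P)c_\dn^*\psi' .
\]
By \eqref{smooth} and \eqref{loc2} it is $O(\bt^{-3/4}(\nu+\delta))$. This proves \eqref{Rt}.

\medskip\noindent\emph{Step 4: conclusion.} First take $q=C/r_0$, so that $\one(|P|\le q)=1$. In \eqref{sigma} bound the minimum by $\delta^{1/3}\bt^{-1/4}$. Then \eqref{chi}, \eqref{T1} and \eqref{Rt} give
\[
\delta\lesssim\nu^2+\la\nu r_0^{-1/2}+\la\delta+\la\delta^{1/3}.
\]
Since $r_0\ge\gamma\la$ and $\la\le\nu\lesssim1$, it follows that $\delta\lesssim\nu^{3/2}$. Now \eqref{sigma} and $\bt\ge c\la^2$ give $\la\sigma_t\lesssim\nu^2\bt^{-1/2}$. We use \eqref{chi} once more, for general $q$. The second claim follows because $\int_0^1(t+q^{-2})^{-3/4}t^{-1/2}dt\le Cq^{1/2}$.
\end{proof}

Note that $[B,A]=d_4^*T_1-d_3^*T_2$. By \eqref{dyad}, the vectors $D\Psi$, $[B,A]\Psi$ and $\nu^{-1}b_1\Psi$ all have norm $O(q^{-1/2})$ on $1+|P|\ge q$. Summing over dyadic shells of $P$, we obtain from Lemma \ref{contact}
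\begin{equation}\label{pairing}
\av{D\Psi,\chi}=O(\nu^2),\qquad\av{[B,A]\Psi,\chi}=O(\nu^2),\qquad\av{b_1\Psi,\chi}=O(\nu^3).
\end{equation}
Let $\varphi=\psi-B\Psi=gD\Psi+\chi$, so that $\|\varphi\|\lesssim\nu$. By \eqref{R}, \eqref{pairing} and Lemma \ref{BB},
\begin{align}
\|\psi\|^2&=\|B\Psi\|^2+\|\varphi\|^2+2\re\av{B\Psi,\varphi}\notag\\
&=\rho_\up\rho_\dn+g^2e_3+2\re\av{b_0\Psi,\varphi}+O(\nu^3).\label{psi2}
\end{align}

Lemma \ref{contact} is not precise enough for the last scalar product. We compute it instead from $\av{[A^*,H]}=0$. Since $[A^*,H_0]=\int_xb_0^*b_2$, $[A^*,b_2]=0$ and $\eta\|[A^*,\cN]\|\le\la^4L^3$, this identity reads
\[
\av{b_0\Psi,b_2\Psi}+g\av{[b,A]\Psi,\psi}+g\av{\psi,[A^*,B]\Psi}=O(\la^4).
\]
We have $[b_2,A]=\Pi_0b_0-D+T_2d_1-T_1d_2$. Moreover $b_2\Psi+g\Pi_0\psi=\varphi$ by \eqref{run}. Hence
\begin{align*}
\av{b_0\Psi,\varphi}=g\Big\{&\av{D\Psi,\psi}-\av{[A^*,B^*B]}-\av{(T_2d_1-T_1d_2)\Psi,\psi}\\
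&-\av{[B,A]\Psi,\varphi}-\av{\varphi,[A^*,B]\Psi}\Big\}+O(\la^4).
\end{align*}
The first term in the braces is $e_2+g\|D\Omega\|^2+O(\nu^2)$, by \eqref{R} and \eqref{pairing}. The second contributes $ge_3'+O(\nu^2)$, by Lemma \ref{BB}. The other three are $O(\nu^2)$:
\begin{itemize}
\item For $\alpha,\beta\in\{1,2\}$ we have $\av{T_\alpha d_\beta\Psi,\psi}=\av{d_\beta\Psi,T_\alpha^*b_0\Psi+T_\alpha^*\psi'}$, and both vectors are $O(\nu)$ by Lemma \ref{basic}.
\item $\av{[B,A]\Psi,gD\Psi+\chi}=O(\la\nu+\nu^2)$, by \eqref{R} and \eqref{pairing}.
\item $[A^*,B]=T_4^*d_3^*+d_4^*T_3^*+T_4^*d_1-T_3^*d_2$, so $\|[A^*,B]\Psi\|\lesssim\nu$ by Lemma \ref{basic}(ii).
\end{itemize}
Thus $\av{b_0\Psi,\varphi}=ge_2+g^2e_3+O(\nu^3)$. Inserting this in \eqref{psi2} proves \eqref{upper}.

\begin{proof}[Proof of Theorem 1]
Let $\bar\nu$ be the supremum of $\nu$ over the range \eqref{run}. It is finite by Lemma \ref{basic}. Integrating \eqref{FH} and using \eqref{upper}, we get
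\[
|\cE(g)-E_3(g)|\lesssim\la\bar\nu^3 .
\]
Comparison with \eqref{lower} gives $\tilde h\lesssim\la\bar\nu^3$ for every $g$. Hence $\bar\nu^4\lesssim\la\bar\nu^3$, that is, $\bar\nu\lesssim\la$. It follows that $\cE(g)=E_3(g)+O(\la^4)$.

By Lemma \ref{apriori}(ii) and \eqref{FH}, passing from $g=\la-\la^4$ to $g=\la$ changes $\cE$ by at most $C\la^4$. This includes $U=\infty$, because in finite volume that energy is the increasing limit of the energies at finite $U$. Finally let $L\to\infty$. By Appendix B, removing $\eta$ changes $e_2$ and $e_3$ by at most $C\la^3$. Restoring the unit of length gives \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary 2]
Suppose that $S/L^3\to s$ along a subsequence. A multiplet of spin $S$ contains a state with $N-M=2S$. Therefore $e(\frac12+s,\frac12-s)\le e(\frac12,\frac12)$.

Take $g=\la-\la^4$ and two equal Fermi seas with $N$ modes each, $N/L^3\to\frac12$. Let $\Psi$ now be a ground state in a sector $(N',M')$ with $N'+M'=2N$ and $(N'-M')/L^3\to2s$, and measure $\cE$ from the kinetic energy of $\Omega$. In the proof of \eqref{lower}, the values of the particle numbers of $\Psi$ entered only in \eqref{energy} and in the first line of \eqref{wick}. For equal seas both depend only on $N'+M'$, so \eqref{lower} remains valid.

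By Theorem 1 and monotonicity in $U$, we have $\cE\le E_3(g)+O(\la^4)$ for large $L$. Hence $\nu\lesssim\la$, and $|N'-M'|/L^3\le\fn\lesssim\la^2$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{apriori}}

(i) We show that adding one particle, say of spin up, costs at most $C$ whenever the density is at most $2$. Let $\Phi$ be a normalized ground state of energy $E$ which is an eigenvector of the translations. Let $\ell$ be a small universal constant.

Suppose first that $r_0\le\ell/10$. Let $0\le\vartheta\le1$ vanish on a cube of side $\ell$, equal $1$ outside the concentric cube of side $2\ell$, and have Lipschitz constant $C/\ell$. Let $F$ be the product of $\vartheta$ over all particles. Then $\|F\Phi\|^2\ge1-C\ell^3\ge1/2$, and
\[
\av{F\Phi,(H-E)F\Phi}=\tfrac12\av{\Phi,[F,[H,F]]\Phi}\le C\ell .
\]
In the state $F\Phi$ the inner cube is empty. A particle can be placed there with kinetic energy $C\ell^{-2}$ and no interaction energy.

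If $r_0>\ell/10$, then $U\le C$ because $\la$ is small. In this case
\[
\int_x\av{c_\up^*(x)\Phi,(H-E)c_\up^*(x)\Phi}\le(12r_0^{-2}+U)\int_x\|c_\up^*(x)\Phi\|^2,
\]
which gives the claim.

(ii) Fix $n$ spins. For $X=(x_1,\dots,x_n)$ let $\Phi(X)=c_{\sigma_1}(x_1)\cdots c_{\sigma_n}(x_n)\Psi$. We first prove that
\begin{equation}\label{dens}
\|\Phi(X)\|\le(Cn)^n .
\end{equation}
Let $v(X)$ be the number of coinciding pairs of opposite spin in $X$. The eigenvalue equation for $\Psi$ gives
\[
\Delta_X\Phi=\Big(H-E_0(N,M)+Uv(X)+u\sum_i(c^*_{-\sigma_i}c_{-\sigma_i})(x_i)\Big)\Phi .
\]
By (i) and the positivity of the last term,
\begin{equation}\label{sub}
\re\av{\Phi,\Delta\Phi}\ge(Uv-Cn)\|\Phi\|^2 .
\end{equation}
Put $\Gamma(X)=r_0^{-2}\sum_{X'\sim X}\|\Phi(X')-\Phi(X)\|^2$, where the sum runs over nearest neighbors. Then $\Delta\|\Phi\|^2\ge\Gamma-Cn\|\Phi\|^2$.

Let $\|\Phi\|^2$ attain its maximum $m$ at $X_0$, and put $f(t)=(e^{t\Delta}\|\Phi\|^2)(X_0)$. We have $f\le m=f(0)$ and $f'\ge(e^{t\Delta}\Gamma)(X_0)-Cnm$. So for each $t$ there is $s\in[t/2,t]$ such that
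\[
(e^{s\Delta}\Gamma)(X_0)\le Cnm,\qquad f(s)\ge(1-Cnt)m .
\]
We now use the Poincar\'e inequality
\[
e^{s\Delta}\|\Phi\|^2-\|e^{s\Delta}\Phi\|^2\le s\,e^{s\Delta}\Gamma .
\]
It follows by differentiating $e^{s'\Delta}\|e^{(s-s')\Delta}\Phi\|^2$ in $s'$ and applying Jensen's inequality. Because the particles are fermions, $\|(p_s*c_\sigma)(x)\|=\|p_s\|_2$, and so $\|e^{s\Delta}\Phi\|\le\|p_s\|_2^n$. Altogether $(1-Cnt)m\le(Ct^{-3/2})^n$. The choice $t=c/n$ proves \eqref{dens}.

If $n\le3$ and $v(X)\ge1$, then \eqref{sub} and \eqref{dens} give $U\|\Phi(X)\|\le Cr_0^{-2}$. Since $u/g=1+\gamma Ur_0^2$, part (ii) follows.

(iii) Let $N_\omega=\int_y\omega\,c_\sigma^*c_\sigma$. Normal ordering $N_\omega^n$ produces at most $n^n$ terms. The polynomial $X$ commutes or anticommutes with the $c$'s, so \eqref{dens} gives
\[
\av{\Theta,N_\omega^n\Theta}\le\|X\|^2s^n,\qquad s=Cn^3(1+\|\omega\|_\infty).
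\]
From $N_\omega\le2s+(2s)^{1-n}N_\omega^n$ we get $\av{\Theta,N_\omega\Theta}\le2s(\|\Theta\|^2+2^{-n}\|X\|^2)$. Taking $n$ to be a large multiple of $|\ln\la|$ proves \eqref{loc1}. The left side of \eqref{loc2} equals
\[
\int_y\omega(y)^2\|\Theta_y\|^2-\int_{y,z}\omega(y)\omega(z)\av{c_\sigma(z)\Theta_y,c_\sigma(y)\Theta_z}.
\]
So \eqref{loc2} follows from Schwarz's inequality and \eqref{loc1}.\qed

\section{The coefficients}

Here we work in infinite volume, with $\rho=1$ and $\eta=0$. The symbol $O(\cdot)$ has its usual meaning, and $|\cdot|$ is the Euclidean norm. Put $f_\alpha^t=\one_{\cM_\alpha}e^{-tw_\alpha}$ and $W=\sum_\alpha w_\alpha(k_\alpha)$, and write $1/W=\int_0^\infty e^{-tW}dt$. We use two elementary bounds on the integrand at time $t$.
\begin{itemize}
\item Its contribution to $\|I_{\alpha\beta}\|$ is at most the product of the $L^2$ norms of the four $f$'s.
\item Its contribution to $\int I_{34}$ is at most the product of any three $L^1$ norms and the remaining sup norm.
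\end{itemize}

\noindent\emph{Boundedness.} Write $k_{1,2}=p/2\pm q$, with $p=-k_3-k_4$. Split all the integrals, including $\Pi_0=\int_q1/(2\eps(q))$, into a low part $|q|\le R$ and a high part $|q|>R$, where $R$ is a large constant.

In the low part all momenta are bounded, and there $\|f_\alpha^t\|_1+\|f_\alpha^t\|_2^2\le C/(1+t)$. So the low parts are bounded in $L^2$.

In the high part $k_1,k_2$ lie outside the seas, and $W=2\eps(q)-\Xi$, where
\[
\Xi=\eps(k_3)+\eps(k_4)-2\eps(p/2)+2\sum_i\big(1-\cos(p_ir_0/2)\big)\eps_i(q)=O(1).
\]
Thus
\begin{equation}\label{exp}
\frac1W-\frac1{2\eps(q)}=\frac\Xi{4\eps(q)^2}+\frac{\Xi^2}{4\eps(q)^2W}=O(|q|^{-4}),
\end{equation}
and the high part of $\Pi_0-I_{34}$ is bounded. Each of $I_{12},I_{14},I_{23}$ is a function of a particle momentum $k$ and of a second variable in a bounded set, and its high part is $O((1+|k|)^{-2})$. Hence the four norms in \eqref{coeff}, as well as $e_2$ and $e_3$, are bounded by a universal constant.

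\medskip\noindent\emph{The regularization.} For $\eta>0$ the finite volume expressions are Riemann sums, and converge as $L\to\infty$. The replacement $w_\alpha\to w_\alpha+\eta$ changes each $I_{\alpha\beta}$, in $L^2$, by at most
\[
Cr_0^{-3}\int_0^\infty\frac{1-e^{-4\eta t}}{(1+t)^2}dt\le Cr_0^{-3}\eta^{1/2}\le C\la^3 .
\]
So it changes $e_2$ and $e_3$ by at most $C\la^3$.

\begin{proof}[Proof of Corollary 1]
Let $r_0\to0$. We have $\mu_\sigma=k_\sigma^2+O(r_0^2)$, and $\eps(k)=k^2+O(r_0^2)$ on bounded sets. The seas differ from balls by sets of measure $O(r_0^2)$. Therefore, on bounded sets and uniformly in $t$, $f_\alpha^t$ differs from its continuum version by $O(r_0^2)$ in $L^1$ and by $O(r_0)$ in $L^2$. We replace one factor at a time. This changes the low part of $e_2$ by $O(r_0^2)$, and the low parts of the $I_{\alpha\beta}$ by $O(r_0)$ in $L^2$.

In the high part,
\[
\Xi=\tfrac12|k_3-k_4|^2+\tfrac14r_0^2\sum_ip_i^2\eps_i(q)+O(r_0^2).
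\]
The integral over $q$ of the last fraction in \eqref{exp} differs from its continuum value by $O(r_0^2)$. In the other fraction we use the definition of $\gamma'$ and the identity $\int_q\eps_i/\eps^2=2\gamma/(3r_0)$, which follows from cubic symmetry. We find that the high part of $\Pi_0-I_{34}$ equals its continuum value minus
\[
r_0\Big(\frac{\gamma'}8|k_3-k_4|^2+\frac\gamma{24}|k_3+k_4|^2\Big)+O(r_0^2).
\]
The integral of $|k_3\pm k_4|^2$ over the two Fermi balls is $\frac35\rho_\up\rho_\dn(k_\up^2+k_\dn^2)$. Hence
\[
e_2=e_2^c-r_0\,\frac{\gamma+3\gamma'}{40}\,\rho_\up\rho_\dn(k_\up^2+k_\dn^2)+O(r_0^2).
\]
The high parts of $I_{12},I_{14},I_{23}$ differ from their continuum values by $O(\min(r_0^2,|k|^{-2}))$. Since $\int(1+|k|)^{-2}\min(r_0^2,|k|^{-2})\,d^3k=O(r_0)$, we conclude that $e_3=e_3^c+O(r_0)$. The corollary now follows from Theorem 1 and $a\le Cr_0$.
\end{proof}

\end{document}
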